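# LOCAL LIMIT THEOREMS FOR $m$-APPROXIMABLE TIME SERIES AND PRODUCTS OF RANDOM MATRICES

Claude

*Autonomous unpublished manuscript*

This paper establishes the local limit theorem for causal functions of independent innovations that can be approximated by $m$-dependent sequences. In dimension one it holds under the classical summability condition for the central limit theorem. No density, Markov property or spectral gap is required. The arithmetic of the problem is governed by one random vector, the total effect of resampling a single innovation. In higher dimensions we give a rate condition with optimal exponent. As an application, the local limit theorem is obtained under a finite second moment for the norm, the coefficients and the joint singular values of products of random matrices of any size. Boundary terms and stable limits are covered as well.

**1. Introduction.** For sums of independent, identically distributed random vectors, the local limit theorem is as complete as the central limit theorem. A finite variance and an arithmetic condition determine the asymptotic probability that the sum falls into a given bounded set (see [11, 24]).

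For dependent sequences the two theories are far apart. Ibragimov [19] and Billingsley [6] obtained the central limit theorem for functions of independent innovations whose $L^2$-distances from $m$-dependent approximations are summable. Aue, Hörmann, Horváth and Reimherr [1] gave the multivariate version and verified the condition for a wide range of volatility models. Local results have needed more structure. They rest on spectral properties of transfer operators [16, 18], on renewal decompositions [14], on uniform ellipticity [9] or on linearity [10]. Others follow from Edgeworth expansions, which require higher moments and control of the characteristic function away from the origin [13, 21]. To our knowledge, no local limit theorem has been available under the summability condition alone.

Products of random matrices are a prominent instance of this gap. Benoist and Quint [3] proved the central limit theorem under a second moment. The local limit theorems of Le Page [22], Benoist and Quint [4] and Grama, Quint and Xiao [15] assume an exponential moment. For $\mathrm{SL}_2(\mathbb C)$, Dinh, Kaufmann and Wu [8] reduced this to two moments for the norm cocycle and three for the coefficients, using function spaces on the Riemann sphere. We know of no second-moment result for larger matrices. For factors that are not identically distributed, see [17].

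The aim of this paper is to close both gaps. The main tool is the $m$-dependent approximation of [1]. Replacing all summands at once produces an error far too large for a local theorem, so we exchange them one at a time. Each error is then damped by the conditional characteristic function of the remaining summands, which is independent of the remote past. This leads to a recursion that can be solved under mere summability. Two ingredients are borrowed: the resampling of innovations is due to Wu [25], and conditioning on separating blocks of innovations is used in [5, 13, 20].

Section 2 contains the assumptions and the main results. Section 3 extends them to boundary terms and heavy tails, and Section 4 treats examples. The central bound on characteristic functions is derived in Appendix A. The remaining proofs are collected in Appendix B.

**2. Main results.** Let $(\varepsilon_j:j\in\mathbb Z)$ be independent and identically distributed elements of a measurable space, and let $\mathcal F_k=\sigma(\varepsilon_j:j\le k)$. We write $|\cdot|$ for the Euclidean norm and the induced matrix norm, and $\|\cdot\|_2$ for the $L^2$-norm. Put $\langle u\rangle=\min\{1,|u|\}$, which is subadditive.

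ASSUMPTION 2.1. The $\mathbb R^d$-valued sequences
$$y_j=f(\varepsilon_j,\varepsilon_{j-1},\ldots),\qquad y_j^{(m)}=f^{(m)}(\varepsilon_j,\ldots,\varepsilon_{j-m}),\quad m\ge0,$$
are given by measurable functions. With $S_n=y_1+\cdots+y_n$, the vectors $S_n/\sqrt n$ converge in distribution to a centered normal law with nonsingular covariance matrix $\Gamma$ and density $p$.

The quality of the approximation is measured in two ways. Let $(\lambda_m)$ be a nonincreasing sequence with $\|\langle y_0-y_0^{(m)}\rangle\|_2\le\lambda_m$, and let
$$\tau_m=E\Big\langle\sum_{j>m}|y_j-y_j^{(j-1)}|\Big\rangle .$$
Thus $\lambda_m$ concerns a single observation, while $\tau_m$ concerns all observations after time $m$.

ASSUMPTION 2.2. One of the following holds.

(a) $\sum_m\lambda_m<\infty$. In addition, $\lambda_m=o(1/(m\log m))$ if $d=2$, and $\lambda_m=o(m^{-d/2})$ if $d\ge3$.

(b) $\tau_m=o(m^{-d/2})$.

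Since $\tau_m\le\sum_{j\ge m}\lambda_j$, in both cases $\tau_m\to0$, that is,
$$\Delta=\sum_{j\ge1}|y_j-y_j^{(j-1)}|<\infty\qquad\text{a.s.}\tag{2.1}$$

Let $(\varepsilon_j')$ be an independent copy of $(\varepsilon_j)$. For a finite set $I\subset\mathbb Z$, let $y_j^I$ be obtained from $y_j$ by replacing $\varepsilon_i$ with $\varepsilon_i'$ for all $i\in I$. By (2.1), the series
$$D_I=\sum_{j\in\mathbb Z}(y_j-y_j^I),\qquad D=D_{\{0\}},\tag{2.2}$$
converge absolutely with probability one; see (A.1). For independent observations, $D$ is the usual symmetrization $y_0-y_0'$.

Let $G$ be the smallest closed subgroup of $\mathbb R^d$ with $P(D\in G)=1$. Lemma A.1 shows that $\mathbb R^d/G$ is compact. Let $\mathfrak m$ be the Haar measure of $G$, normalized so that its ratio to Lebesgue measure on large balls tends to one.

THEOREM 2.1 (Local limit theorem). *Let Assumptions 2.1 and 2.2 hold. Then, for every continuous $h$ with compact support,*
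$$\sup_{x\in\mathbb R^d}\Big|n^{d/2}E[h(S_n-x)]-p\Big(\frac x{\sqrt n}\Big)E\Big[\int_Gh(S_n-x+u)\,\mathfrak m(du)\Big]\Big|\to0.\tag{2.3}$$
*In particular, if $G=\mathbb R^d$, then for every bounded Borel set $B$ whose boundary has measure zero,*
$$\sup_{x\in\mathbb R^d}\big|n^{d/2}P(S_n\in x+B)-p(x/\sqrt n)\,\mathrm{Leb}(B)\big|\to0.\tag{2.4}$$

If instead $G$ is a lattice and $y_0\in b+G$ almost surely, then (2.3) gives
$$n^{d/2}P(S_n=x)=\mathrm{covol}(G)\,p(x/\sqrt n)+o(1)$$
uniformly in $x\in nb+G$. In general, the correction in (2.3) depends only on the law of $S_n$ modulo $G$. The group $G$ plays the role of the cohomological conditions in [9, 16], but it is read off from one explicit random vector. For $d=1$, we have $G=\mathbb R$ as soon as the law of $D$ is not purely atomic.

The next statement has the hypothesis of Theorem A.1 in [1].

COROLLARY 2.1. *Let $E[y_0]=0$, $E[|y_0|^2]<\infty$ and*
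$$\sum_{m\ge1}\|y_0-y_0^{(m)}\|_2<\infty,\tag{2.5}$$
*and let $\Gamma=\sum_j\mathrm{Cov}(y_0,y_j)$ be nonsingular. If $d=1$, then (2.3) holds. If $d=2$ and $G=\mathbb R^2$, then (2.4) holds.*

Some restriction on the dimension is unavoidable here.

THEOREM 2.2 (Necessity of a rate). *For every $d\ge1$ there is a sequence satisfying Assumption 2.1, with $G=\mathbb R^d$,*
$$\tau_m=O(m^{-d/2})\qquad\text{and}\qquad\|y_0-y_0^{(m)}\|_2=O(m^{-d/4}),$$
*for which (2.4) fails.*

Hence Assumption 2.2(b) is sharp in every dimension, and (2.5) is insufficient for $d\ge5$. We do not know whether (2.5) suffices for $d=3$ and $d=4$, nor the optimal exponent in Assumption 2.2(a). The proofs are given in Appendices B.1 and B.2.

**3. Extensions.** Two generalizations come from the same proof. The first is needed for matrix products.

3.1. *Initial values and boundary terms.* Let $Y_j$ and $Z_j$, $j\ge1$, be $\mathcal F_j$-measurable random vectors, not necessarily stationary. Suppose that there are vectors $z_j^{(m)}=g^{(m)}(\varepsilon_j,\ldots,\varepsilon_{j-m})$ such that
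$$\|\langle Y_j-y_j^{(m)}\rangle\|_2\le\lambda_m,\qquad\|\langle Z_j-z_j^{(m)}\rangle\|_2\le\lambda_m,\qquad j>m\ge0.\tag{3.1}$$
Put $T_n=Y_1+\cdots+Y_{n-1}+Z_n$. If $(\lambda_m)$ is summable, then $\sum_j|Y_j-y_j|<\infty$ almost surely and $(Z_n)$ is tight. Therefore
$$T_n-S_n=O_P(1).\tag{3.2}$$

THEOREM 3.1. *If Assumptions 2.1 and 2.2(a) and condition (3.1) hold, and $G=\mathbb R^d$, then (2.4) holds with $T_n$ in place of $S_n$.*

3.2. *Heavy tails.* The coefficients $\lambda_m$ and $\tau_m$ involve no moments of the observations, so the normal limit is not essential.

THEOREM 3.2. *Let $0<\alpha\le2$. Suppose that $n^{-1/\alpha}S_n$ converges in distribution to a law with density $p$ and characteristic function $\varphi$, where $|\varphi(s)|\le e^{-c|s|^\alpha}$ for some $c>0$. Assume one of the following.*

(a) *$\sum_m\lambda_m<\infty$. In addition, $\lambda_m=o(1/(m\log m))$ if $d=\alpha$, and $\lambda_m=o(m^{-d/\alpha})$ if $d>\alpha$.*

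(b) *$\tau_m=o(m^{-d/\alpha})$.*

*Then the conclusions of Theorem 2.1 hold with $n^{1/\alpha}$ in place of $\sqrt n$ and $n^{d/\alpha}$ in place of $n^{d/2}$.*

**4. Examples.** We first illustrate the arithmetic criterion for two time series models and then turn to random matrices.

4.1. *Linear and GARCH processes.* For a linear process $y_j=\sum_{\ell\ge0}C_\ell\varepsilon_{j-\ell}$ with summable coefficients, $D=(\sum_\ell C_\ell)(\varepsilon_0-\varepsilon_0')$. The criterion is thus the classical one, applied to the innovations multiplied by the long-run coefficient. For GARCH models it holds even if the innovations are discrete.

THEOREM 4.1. *Let $r_j=\sigma_j\varepsilon_j$ and $\sigma_j^2=\omega+a\sigma_{j-1}^2+br_{j-1}^2$ define a stationary GARCH(1,1) process with $\omega,a,b>0$. If $\varepsilon_0^2$ is not constant and $E[(a+b\varepsilon_0^2)^2]<1$, then (2.4) holds for $y_j=r_j^2-E[r_0^2]$.*

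4.2. *Norms and coefficients of random matrix products.* Let the $\varepsilon_j$ take values in $\mathrm{GL}_N(\mathbb R)$, $N\ge2$, and let $A_n=\varepsilon_n\cdots\varepsilon_1$. Denote by $\Sigma$ the semigroup generated by the support of $\varepsilon_0$. It is *strongly irreducible* if it preserves no finite union of proper nonzero subspaces. It is *proximal* if it contains a matrix with a simple dominant eigenvalue. Assume that
$$E\big[\log^2\max\{|\varepsilon_0|,|\varepsilon_0^{-1}|\}\big]<\infty.\tag{4.1}$$
Under these three conditions, it is shown in [3] that $(\log|A_n|-n\gamma)/\sqrt n$ converges in distribution to $N(0,\Gamma)$ with $\Gamma>0$, where $\gamma$ is the top Lyapunov exponent.

THEOREM 4.2. *Let $\Sigma$ be strongly irreducible and proximal, and let (4.1) hold. Let $U$ be a nonzero matrix with $N$ rows and $V$ a nonzero matrix with $N$ columns. Then, for every bounded interval $B$,*
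$$\sup_{x\in\mathbb R}\big|\sqrt n\,P(\log|VA_nU|-n\gamma\in x+B)-p(x/\sqrt n)\,\mathrm{Leb}(B)\big|\to0.$$

Taking $U$ and $V$ to be the identity or a vector gives the operator norm, the norm cocycle and the matrix coefficients. The exponent 2 in (4.1) cannot be lowered. To see this, multiply the matrices by independent scalars whose logarithms have infinite variance.

4.3. *Joint law of the singular values.* Let the $\varepsilon_j$ take values in $\mathrm{SL}_N(\mathbb R)$ and let $\Sigma$ be Zariski dense. The vector $\kappa(g)=(\log|\wedge^ig|:1\le i<N)$ lists the partial sums of the logarithms of the singular values of $g$. By [3], under (4.1) there is $\gamma\in\mathbb R^{N-1}$ such that $(\kappa(A_n)-n\gamma)/\sqrt n$ has a nonsingular centered normal limit.

THEOREM 4.3. *If $\Sigma$ is Zariski dense in $\mathrm{SL}_N(\mathbb R)$ and (4.1) holds, then (2.4) holds with $d=N-1$ and $\kappa(A_n)-n\gamma$ in place of $S_n$.*

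The proofs of Theorems 4.1–4.3 are given in Appendices B.3 and B.4.

## APPENDIX A: A BOUND FOR CHARACTERISTIC FUNCTIONS

In this appendix we assume (2.1) and the convergence in distribution required in Theorem 3.2. The normal case is $\alpha=2$. Define
$$G^\perp=\{t:t\cdot D\in2\pi\mathbb Z\text{ a.s.}\},\qquad r(t)=\mathrm{dist}(t,G^\perp),\qquad q=3+d/\alpha.$$
For a bounded sequence $(c_m)$, put $\tilde c_n=\sum_{i\ge1}6^{-qi}c_{\lfloor n/6^i\rfloor}$.

THEOREM A.1. *For every $L>0$ there is a constant $C$ such that the following hold for $n\ge1$, $|t|\le L$ and $t\notin G^\perp$.*

(a) *If $\sum_m\lambda_m<\infty$ and (3.1) holds, then*
$$|E[e^{it\cdot T_n}]|\le C(nr(t)^\alpha)^{-q}+Cr(t)^{-\alpha}\tilde\lambda_n .$$
*If (3.1) holds with $|\cdot|$ in place of $\langle\cdot\rangle$, the last term may be multiplied by $|t|$.*

(b) *$|E[e^{it\cdot S_n}]|\le C(nr(t)^\alpha)^{-q}+C\tilde\tau_n$.*

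Part (a) covers $S_n$, by taking $Y_j=Z_j=y_j$ and $z_j^{(m)}=y_j^{(m)}$.

With $c_L=\max\{2,L\}$, we have $|e^{it\cdot u}-e^{it\cdot v}|\le c_L\langle u-v\rangle$ for $|t|\le L$. If $k=\max I$ and $j>k$, then $y_j^{(j-k-1)}$ is not affected by resampling $I$. Hence $\sum_{j>k}|y_j-y_j^I|$ is at most the sum of two variables distributed as $\Delta$, and
$$E\Big\langle\sum_{j>k+m}|y_j-y_j^I|\Big\rangle\le2\tau_m.\tag{A.1}$$
Let $\mathcal G_I=\sigma(\varepsilon_j:j\notin I)$ and
$$\chi_m(t)=E\big|E[e^{it\cdot S_{2m}}\mid\mathcal G_{[1,m]}]\big|.$$

LEMMA A.1. *The group $G^\perp$ is discrete, so that $\mathbb R^d/G$ is compact. For all $L,\epsilon>0$ there is $H$ such that $\chi_m(t)\le\epsilon$ whenever $|t|\le L$ and $m\ge Hr(t)^{-\alpha}$.*

PROOF. Let $\rho_I(t)=E[e^{it\cdot D_I}]$ and $\rho_m=\rho_{[1,m]}$. Write $S_n^I$ for the resampled sum.

*Step 1.* Given $\mathcal G_I$, the sums $S_n$ and $S_n^I$ are independent and identically distributed. For $I\subset[1,\infty)$, this gives
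$$\rho_I(t)=\lim_{n\to\infty}\big\|E[e^{it\cdot S_n}\mid\mathcal G_I]\big\|_2^2 .$$
So $\rho_I\in[0,1]$, and $\rho_I$ decreases as $I$ grows. Resampling one index at a time writes $D_I$ as a sum of vectors distributed as $D$. Therefore $D_I\in G$ almost surely, and $\rho_I$ is $G^\perp$-periodic. Moreover, by the Cauchy–Schwarz inequality and (A.1),
$$\chi_m(t)^2\le\rho_m(t)+2c_L\tau_m.\tag{A.2}$$

*Step 2.* We show that $\rho_m(t)\to0$ for $t\notin G^\perp$. In this case $\rho_1(t)<1$. Take $I=\{\ell,2\ell,\ldots,k\ell\}$ and decompose $D_I$ into $k$ terms as in Step 1. The vector $D$ is a limit in probability of functions of $\varepsilon_0'$ and finitely many $\varepsilon_j$. The corresponding approximations of the $k$ terms are independent once $\ell$ is large. Hence $\rho_I(t)\to\rho_1(t)^k$ as $\ell\to\infty$. By monotonicity, $\lim_m\rho_m(t)\le\rho_1(t)^k$ for every $k$.

*Step 3.* Let $\tilde S_m=\sum_{j=1}^my_j^{(j-1)}$, and let $\tilde S_m'$ be the same function of $\varepsilon_1',\ldots,\varepsilon_m'$. By (2.1) and the remark before (A.1),
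$$S_m=\tilde S_m+O_P(1),\qquad D_{[1,m]}=\tilde S_m-\tilde S_m'+O_P(1).$$
Consequently $\rho_m(m^{-1/\alpha}s)\to|\varphi(s)|^2$, locally uniformly in $s$.

Fix $\eta\in(0,1)$ and choose $H_0\ge1$ with $e^{-2cH_0}<\eta$. For $0<|t|\le1$ and $m=\lceil H_0|t|^{-\alpha}\rceil$, the vector $s=m^{1/\alpha}t$ satisfies $H_0\le|s|^\alpha\le2H_0$. Thus there is $r_0>0$ such that $\rho_m(t)\le\eta$ for $0<|t|\le r_0$ and $m\ge2H_0|t|^{-\alpha}$. Since $\rho_m=1$ on $G^\perp$, this group is discrete.

*Step 4.* By periodicity, $\rho_m(t)\le\eta$ if $0<r(t)\le r_0$ and $m\ge2H_0r(t)^{-\alpha}$. On the compact set $\{|t|\le L,\ r(t)\ge r_0\}$, Step 2 and Dini's theorem give $\rho_m\to0$ uniformly. Finally, $r(t)\le L$, so a large $H$ forces $m$ to be large. The assertion follows from (A.2) with $\eta$ small. □

LEMMA A.2. *Let $\eta_j$, $1\le j\le5m$, be $\mathcal F_j$-measurable and of modulus one. Suppose that $\eta_j$ is a function of $(\varepsilon_i:i>2m)$ if $j>3m$, and of $(\varepsilon_i:i>3m)$ if $j>4m$. Put*
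$$\Phi=E\Big[\prod_{m<j\le3m}\eta_j\Bigm|\mathcal G_{(m,2m]}\Big],\qquad\Psi=E\Big[\prod_{4m<j\le5m}\eta_j\Bigm|\mathcal F_{4m}\Big].$$
*Then $|E[\eta_1\cdots\eta_{5m}\mid\mathcal F_0]|\le E[|\Phi|\mid\mathcal F_0]\,E|\Psi|$.*

PROOF. Condition first on $\mathcal F_{4m}$, which replaces the last $m$ factors by $\Psi$. Next condition on $\mathcal G_{(m,2m]}$. Only the factors with $m<j\le3m$ involve the innovations that are integr\-ated out, and they are replaced by $\Phi$. Now take absolute values. The variable $\Phi$ is $\mathcal F_{3m}$-measurable, and $\Psi$ is independent of $\mathcal F_{3m}$. □

PROOF OF THEOREM A.1. Fix $t$, and put $\chi=6^{-q}$ and $m_0=\lceil Hr(t)^{-\alpha}\rceil$. We begin with (a). Since $(\lambda_m)$ is nonincreasing and summable, $m\lambda_m\to0$. By Lemma A.1, we can choose $H$ independently of $t$ so that
$$\chi_m(t)+2c_Lm\lambda_m\le\chi\quad(m\ge m_0),\qquad12c_L\sum_{m\ge m_0}\lambda_m\le\tfrac14.\tag{A.3}$$
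Let $\theta=c_L$, or $\theta=|t|$ if (3.1) holds without truncation.

*Step 1.* For $M\ge0$ and $k<n$, let
$$\Pi^M_{k,n}=\exp\big(it\cdot(y^{(M)}_{k+1}+\cdots+y^{(M)}_{n-1}+z_n^{(M)})\big),$$
and let $\Pi^M_{n,n}=1$. Put $\psi_n^M=\|E[\Pi^M_{0,n}\mid\mathcal F_0]\|_2$. By stationarity, $\|E[\Pi^M_{k,n}\mid\mathcal F_k]\|_2=\psi^M_{n-k}$. In particular, $\psi_n^M$ is nonincreasing in $n$.

Let $\psi_0=1$. For $n\ge1$, let $\psi_n$ be the supremum of $|E[e^{it\cdot T_n}]|$ and of all $\psi_n^M$ with $M\ge\lfloor n/6\rfloor$.

*Step 2.* Let $n\ge6m_0$ and $m=\lfloor n/6\rfloor$. Let $\zeta_1,\ldots,\zeta_n$ be the factors of $\Pi^m_{0,n}$. Let $\eta_1,\ldots,\eta_n$ be the factors of $e^{it\cdot T_n}$, or those of $\Pi^M_{0,n}$ for some $M\ge m$. By (3.1), stationarity of the approximations and the triangle inequality, $\|\eta_j-\zeta_j\|_2\le2\theta\lambda_m$ for $j>m$. We have
$$\eta_1\cdots\eta_n=\eta_1\cdots\eta_m\,\Pi^m_{m,n}+\sum_{k=m+1}^n\eta_1\cdots\eta_{k-1}(\eta_k-\zeta_k)\,\Pi^m_{k,n}.$$
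The variable $\Psi_k=E[\Pi^m_{k,n}\mid\mathcal F_k]$ is a function of $\varepsilon_{k-m+1},\ldots,\varepsilon_k$. For $k\ge m$ it is therefore independent of $\mathcal F_0$, and the conditional Cauchy–Schwarz inequality gives
$$E\big[|\eta_k-\zeta_k||\Psi_k|\bigm|\mathcal F_0\big]\le E\big[|\eta_k-\zeta_k|^2\bigm|\mathcal F_0\big]^{1/2}\,\psi^m_{n-k}.$$
Conditioning each term on $\mathcal F_k$, then on $\mathcal F_0$, and taking $L^2$-norms yields
$$\|E[\eta_1\cdots\eta_n\mid\mathcal F_0]\|_2\le\psi^m_{n-m}+2\theta\lambda_m\sum_{\ell<n}\psi^m_\ell.\tag{A.4}$$

*Step 3.* Apply Lemma A.2 to the factors of $\Pi^m_{0,5m}$. Here $\Phi$ is independent of $\mathcal F_0$. Comparing $y_j^{(m)}$ with $y_j$ for $m<j\le3m$ and using (A.3), we get $E|\Phi|\le\chi$. Also $E|\Psi|\le\psi_m^m$. Hence $\psi^m_{n-m}\le\psi^m_{5m}\le\chi\psi^m_m$.

Since $\psi_\ell^m\le\psi_\ell$ for all $\ell\le n$, inequality (A.4) becomes
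$$\psi_n\le\chi\psi_{\lfloor n/6\rfloor}+2\theta\lambda_{\lfloor n/6\rfloor}\sum_{\ell<n}\psi_\ell,\qquad n\ge6m_0.\tag{A.5}$$

*Step 4.* Let $Q_K=\sum_{n=0}^K\psi_n$. Sum (A.5) over $6m_0\le n\le K$, noting that each value of $\lfloor n/6\rfloor$ occurs at most six times. By (A.3),
$$Q_K\le6m_0+6\chi Q_K+\tfrac14Q_K.$$
As $6\chi\le1/4$, we obtain $Q_K\le12m_0$ for all $K$. Thus
$$\psi_n\le\chi\psi_{\lfloor n/6\rfloor}+24\theta m_0\lambda_{\lfloor n/6\rfloor},\qquad n\ge6m_0.$$
Iterate this until the index drops below $6m_0$. The number $J$ of steps satisfies $6^{-J}<6m_0/n$. Therefore
$$\psi_n\le(6m_0/n)^q+24\cdot6^q\,\theta m_0\tilde\lambda_n .$$
Since $m_0\le Cr(t)^{-\alpha}$, part (a) follows.

*Step 5.* For (b), choose $H$ so that $\chi_m(t)\le\chi$ for $m\ge m_0$. Let $\psi_n'=E|E[e^{it\cdot S_n}\mid\mathcal F_0]|$, which is nonincreasing in $n$.

In $S_{5m}$, replace $y_j$ by $y_j^{(j-2m-1)}$ for $3m<j\le4m$, and by $y_j^{(j-3m-1)}$ for $4m<j\le5m$. This changes $e^{it\cdot S_{5m}}$ by at most $2c_L\tau_m$ in $L^1$. Lemma A.2 applies to the modified factors, with $E|\Phi|=\chi_m(t)$ and $E|\Psi|\le\psi_m'+c_L\tau_m$. With $m=\lfloor n/6\rfloor\ge m_0$, we get
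$$\psi_n'\le\psi_{5m}'\le\chi\psi_m'+3c_L\tau_m .$$
Iterating as in Step 4 proves (b). □

## APPENDIX B: MATHEMATICAL PROOFS

**B.1. Proofs of Theorems 2.1, 3.1, 3.2 and Corollary 2.1.** Put $b_n=n^{1/\alpha}$ and $\phi_n(t)=E[e^{it\cdot S_n}]$. We first determine the behavior of $\phi_n$ near $G^\perp$.

LEMMA B.1. *For $t_0\in G^\perp$ and $s\in\mathbb R^d$, $\phi_n(t_0+s/b_n)-\phi_n(t_0)\varphi(s)\to0$.*

PROOF. Let $k=\lfloor\sqrt n\rfloor$ and $I=(k,n-k]$. We have
$$S_n-S_n^I=D_I-\sum_{j>n}(y_j-y_j^I),$$
and $t_0\cdot D_I\in2\pi\mathbb Z$. By (A.1), $e^{it_0\cdot S_n}-e^{it_0\cdot S_n^I}\to0$ in $L^1$.

Let $\tilde S=\sum_{j\in I}y_j^{(j-k-1)}$. By (2.1) and $S_k/b_n=o_P(1)$, we have $(S_n-\tilde S)/b_n=o_P(1)$. Now $\tilde S$ is a function of $(\varepsilon_j:j\in I)$, while $S_n^I$ is independent of these innovations and distributed as $S_n$. Hence
$$\phi_n(t_0+s/b_n)=E[e^{it_0\cdot S_n^I}]\,E[e^{is\cdot\tilde S/b_n}]+o(1)=\phi_n(t_0)\varphi(s)+o(1).\qquad\square$$

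PROOF OF THEOREMS 2.1 AND 3.2. Theorem 2.1 is the case $\alpha=2$ of Theorem 3.2.

*Step 1.* Let $w(m)$ be $(1+m)^{-1}$, $((1+m)\log(2+m))^{-1}$ or $(1+m)^{-d/\alpha}$. In each case $w(\lfloor n/6^i\rfloor)\le C6^{(q-1)i}w(n)$. By dominated convergence, $c_m=o(w(m))$ implies $\tilde c_n=o(w(n))$.

Fix $L>0$ and $R\ge1$. Only finitely many points of $G^\perp$ lie within distance $2L$ of the origin. Under (a), Theorem A.1 therefore gives
$$b_n^d\int_{|t|\le L,\ r(t)>R/b_n}|\phi_n(t)|\,dt\le CR^{d-q\alpha}+Cb_n^d\tilde\lambda_n\int_{1/b_n}^Lr^{d-1-\alpha}\,dr.\tag{B.1}$$
The last term is of order $n\tilde\lambda_n$, $n(\log n)\tilde\lambda_n$ or $n^{d/\alpha}\tilde\lambda_n$ according as $d<\alpha$, $d=\alpha$ or $d>\alpha$. It tends to zero in each case. Under (b) it is replaced by $Cn^{d/\alpha}\tilde\tau_n$, which also tends to zero.

*Step 2.* Let $\mathcal H$ be the class of continuous functions $h$ such that $h(u)=O((1+|u|)^{-d-1})$ and $\hat h(t)=\int h(u)e^{-it\cdot u}du$ has compact support. For $h\in\mathcal H$,
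$$E[h(S_n-x)]=(2\pi)^{-d}\int\hat h(t)e^{-it\cdot x}\phi_n(t)\,dt.$$
On the ball of radius $R/b_n$ around each $t_0\in G^\perp$, substitute $t=t_0+s/b_n$ and apply Lemma B.1 and dominated convergence. Outside these balls use (B.1). Letting $n\to\infty$ and then $R\to\infty$, we obtain, uniformly in $x$,
$$b_n^dE[h(S_n-x)]=p(x/b_n)\sum_{t\in G^\perp}\hat h(t)e^{-it\cdot x}\phi_n(t)+o(1).\tag{B.2}$$
The Poisson summation formula reads
$$\int_Gh(v+u)\,\mathfrak m(du)=\sum_{t\in G^\perp}\hat h(t)e^{it\cdot v}.$$
Hence (B.2) is (2.3) for $h\in\mathcal H$.

*Step 3.* Let $k$ be a nonnegative Schwartz function with integral one and compactly supported Fourier transform. Put $h_0=k*(1+|\cdot|)^{-d-1}$. Then $h_0\in\mathcal H$, and $h_0$ is bounded below by a positive multiple of $(1+|\cdot|)^{-d-1}$.

Let $h$ be continuous with compact support and let $\epsilon>0$. Convolving $h$ with $\delta^{-d}k(\cdot/\delta)$ for small $\delta$ gives $h_\epsilon\in\mathcal H$ with $|h-h_\epsilon|\le\epsilon h_0$. By (B.2), both terms in (2.3) are bounded uniformly in $n$ and $x$ when evaluated at $h_0$. Both are positive linear functionals of the test function, so (2.3) passes from $h_\epsilon$ to $h$.

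If $G=\mathbb R^d$, then $\mathfrak m$ is Lebesgue measure, and (2.4) follows by enclosing the indicator of $B$ between continuous functions. □

PROOF OF THEOREM 3.1. Here $G^\perp=\{0\}$. Theorem A.1(a) gives (B.1) for $T_n$, and (3.2) gives $E[e^{is\cdot T_n/\sqrt n}]\to\varphi(s)$. Steps 2 and 3 apply unchanged. □

PROOF OF COROLLARY 2.1. The central limit theorem is Theorem A.1 of [1]. Put $y_j^{(0)}=0$ and replace each approximation by the best one of the same or lower order. Then $\lambda_m=\|y_0-y_0^{(m)}\|_2$ is nonincreasing and summable. For $d=1$, Theorem 2.1 applies.

For $d=2$ and $G=\mathbb R^2$, we have $r(t)=|t|$, and the additional factor $|t|$ in Theorem A.1(a) is available. The last term of (B.1) is then $O(n\tilde\lambda_n)=o(1)$, and the rest of the proof is the same. □

**B.2. Proof of Theorem 2.2.** Let $\varepsilon_j=(\xi_j,u_j)$, where $\xi_j$ is standard normal in $\mathbb R^d$ and $u_j$ is an independent nonnegative integer with $P(u_j>\ell)=(\ell+2)^{-1-d/2}$ for $\ell\ge0$. Define
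$$y_j=\xi_j\prod_{\ell\ge0}1\{u_{j-\ell}\le\ell\},$$
and obtain $y_j^{(m)}$ by restricting the product to $\ell\le m$. Thus the value $u_i$ switches the process off during $[i,i+u_i)$.

Both $\|y_0-y_0^{(m)}\|_2^2$ and $\tau_m$ are at most $d\sum_{\ell>m}P(u_0>\ell)=O(m^{-d/2})$. Given the $u_j$, the sum $S_n$ is centered normal with covariance $K_n\,\mathrm{Id}$, where $K_n$ counts the times in $[1,n]$ at which the process is on. By the ergodic theorem, $K_n/n\to P(y_0\ne0)>0$. So Assumption 2.1 holds.

Given the $u_j$ and $u_0'$, the vector $D$ is normal, and it is nonsingular on the event $\{y_0\neq0\}$. Hence $G=\mathbb R^d$. Finally, for some $c>0$,
$$P(S_n=0)\ge P(u_{-\ell}>n+\ell\text{ for some }\ell\ge0)\ge1-\exp\Big(-\sum_{\ell\ge n}P(u_0>\ell)\Big)\ge cn^{-d/2}.$$
This contradicts (2.4) with $x=0$ and $B$ a small ball around the origin. □

**B.3. Proof of Theorem 4.1.** Put $\xi_j=\varepsilon_j^2$ and $M_j=a+b\xi_j$, so that $\sigma_j^2=\omega\sum_{k\ge0}M_{j-1}\cdots M_{j-k}$. Truncating this series as in [1] gives (2.5), because $\|M_0\|_2<1$. The $r_j^2$ are nondecreasing functions of the independent $\xi_i$. Their covariances are therefore nonnegative, and $\Gamma\ge\mathrm{Var}(r_0^2)>0$. The recursion for $\sigma_j^2$ yields
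$$D=\sigma_0^2\,(\xi_0-\xi_0')\Big(1+b\sum_{j\ge1}\xi_jM_1\cdots M_{j-1}\Big).$$
The cofactor of $\sigma_0^2$ is independent of $\sigma_0^2$ and nonzero with positive probability. By Corollary 2.1, it suffices to show that $\sigma_0^2$ has no atoms.

We use the standard argument for perpetuities. Suppose there are atoms, and let $F$ be the finite set of those with maximal mass. Since $\sigma_1^2=\omega+M_0\sigma_0^2$ has the law of $\sigma_0^2$, the map $s\mapsto(s-\omega)/M_0$ permutes $F$ almost surely. Summing over $F$ shows that $M_0$ is constant, a contradiction. □

**B.4. Proofs of Theorems 4.2 and 4.3.** For a matrix $M$, let $s_1\ge s_2$ be its two largest singular values, and let $e(M)$ and $f(M)$ be its leading left and right unit singular vectors. Then
$$|M-s_1e(M)f(M)^T|=s_2.\tag{B.3}$$
Under the assumptions of Theorem 4.2, the following classical facts hold (see Chapter III of [7]).

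(i) $n^{-1}\log(s_2/s_1)(A_n)$ converges almost surely to a negative constant.

(ii) The directions of $e(\varepsilon_0\varepsilon_{-1}\cdots\varepsilon_{-n})$ and $f(A_n)$ converge almost surely. Their limit laws $\nu$ and $\nu^*$ give no mass to proper subspaces.

By (ii) and compactness of the unit sphere,
$$\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{|v|=1}\big[P(|e(A_n)\cdot v|\le\delta)+P(|f(A_n)\cdot v|\le\delta)\big]=0.\tag{B.4}$$

The next lemma provides the $m$-dependent approximation. Exponential estimates of this kind are obtained by pivoting in [23], following a method of Gouëzel. A weaker rate suffices here and has a short proof.

LEMMA B.2. *There are $C,c>0$ with the following property. Let $U,U'$ be nonzero matrices with $N$ rows, and $V,V'$ nonzero matrices with $N$ columns. With probability at least $1-Ce^{-c\sqrt n}$, the four norms below are positive and*
$$\Big|\log\frac{|VA_nU|\,|V'A_nU'|}{|VA_nU'|\,|V'A_nU|}\Big|\le Ce^{-c\sqrt n}.$$

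PROOF. We may assume that $n$ is large. Let $K=\lfloor\sqrt n\rfloor$ and write $A_n=B_K\cdots B_1$, where each $B_i$ is a product of at least $K$ consecutive factors. Put $U_i=B_{i-1}\cdots B_1U$ and $V_i=VB_K\cdots B_{i+1}$, and define $U_i'$ and $V_i'$ likewise.

Let $\mathcal L_i$ be the event that at least one of the following occurs:
$$|V_ie(B_i)|\le\delta|V_i|,\qquad|V_i'e(B_i)|\le\delta|V_i'|,\qquad(s_2/s_1)(B_i)>e^{-c_0K}.$$
Let $\mathcal R_i$ be the event that $|f(B_i)^TU_i|\le\delta|U_i|$ or $|f(B_i)^TU_i'|\le\delta|U_i'|$.

For every vector $e$ we have $|V_ie|\ge|V_i||e\cdot f(V_i)|$, and an analogous bound holds for $U_i$. By (i) and (B.4), we can fix $\delta,c_0>0$ such that, for large $n$,
$$P(\mathcal L_i\mid B_{i+1},\ldots,B_K)\le\tfrac1{16},\qquad P(\mathcal R_i\mid B_1,\ldots,B_{i-1})\le\tfrac1{16}.$$
The event $\mathcal L_i$ is determined by $B_i,\ldots,B_K$. Hence the probability that at least $K/2$ of the $\mathcal L_i$ occur is at most $2^K16^{-K/2}=2^{-K}$. The same holds for the $\mathcal R_i$, by conditioning in the opposite order.

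So, with probability at least $1-2^{1-K}$, there is an $i$ for which neither event occurs. For this $i$, (B.3) gives
$$|VA_nU|=s_1(B_i)\,|V_ie(B_i)|\,|f(B_i)^TU_i|\,(1+\vartheta),\qquad|\vartheta|\le\delta^{-2}e^{-c_0K},$$
and similarly for the other three norms. The main terms cancel in the ratio. □

PROOF OF THEOREM 4.2. *Step 1.* We may assume $|U|=1$. Fix a unit vector $v$ and put $P_{j,m}=\varepsilon_{j-1}\cdots\varepsilon_{j-m}$. Define
$$Y_j=\log\frac{|A_jU|}{|A_{j-1}U|}-\gamma,\qquad y_j^{(m)}=\log\frac{|\varepsilon_jP_{j,m}v|}{|P_{j,m}v|}-\gamma .$$
Define $Z_j$ and $z_j^{(m)}$ in the same way, with the matrix in the numerator multiplied by $V$ on the left. If that numerator vanishes, assign the value zero.

For $j>m$ we have $A_{j-1}U=P_{j,m}A_{j-m-1}U$. Apply Lemma B.2 to $P_{j,m}$, conditionally on all other innovations. This gives (3.1) with $\lambda_m=Ce^{-c\sqrt m}$, for new constants $C$ and $c$. It gives the same bound for $y_j^{(M)}-y_j^{(m)}$ when $M\ge m$.

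By (i), (ii) and (B.3), the direction of $P_{j,m}v$ converges in probability, as $m\to\infty$, to that of a unit vector $x_{j-1}$. This direction has law $\nu$ and is $\mathcal F_{j-1}$-measurable, and $x_j$ is parallel to $\varepsilon_jx_{j-1}$. Therefore $y_j=\log|\varepsilon_jx_{j-1}|-\gamma$ satisfies $\|\langle y_0-y_0^{(m)}\rangle\|_2\le\lambda_m$.

Outside an event of probability $O(e^{-c\sqrt n})$, we have $T_n=\log|VA_nU|-n\gamma$. With $U=V=\mathrm{Id}$, relation (3.2) and the central limit theorem of [3] give Assumption 2.1. By Theorem 3.1, it remains to prove that $G=\mathbb R$.

*Step 2.* Let $g=A_k$, and let $g'$ be its resampled copy. For $I=[1,k]$, the series (2.2) telescopes. By (i), (ii) and (B.3),
$$D_{[1,k]}=\lim_{n\to\infty}\log\frac{|\varepsilon_n\cdots\varepsilon_{k+1}gx_0|}{|\varepsilon_n\cdots\varepsilon_{k+1}g'x_0|}=\log|w^Tgx_0|-\log|w^Tg'x_0|.\tag{B.5}$$
Here the direction of the unit vector $w$ has law $\nu^*$, and $w,x_0,g,g'$ are independent. By (ii), $w^TMx_0\ne0$ almost surely for every nonzero matrix $M$.

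Take $k=1$, and apply this to $M=g\pm e^sg'$ with $s\in\mathbb R$. Given $g$ and $g'$ that are not proportional, the variable (B.5) has no atoms. Such pairs have positive probability. Otherwise $\Sigma$ would consist of multiples of the powers of one matrix, and the dominant eigenline of a proximal element would be invariant. So the law of $D$ is not purely atomic, and $G=\mathbb R$. □

PROOF OF THEOREM 4.3. By Zariski density, each semigroup $\wedge^i\Sigma$ is strongly irreducible and proximal [12]. Apply Step 1 of the previous proof to each $\wedge^i\varepsilon_j$, with $U=V=\mathrm{Id}$. This verifies all hypotheses of Theorem 3.1 except $G=\mathbb R^{N-1}$.

Let $t\in G^\perp$. Let $w_i$ and $x_{0,i}$ be the vectors in (B.5) for $\wedge^i$, and put
$$\beta(g)=\sum_{i<N}t_i\log|w_i^T(\wedge^ig)x_{0,i}|.$$
Since $t\cdot D_{[1,k]}\in2\pi\mathbb Z$ almost surely, the function $(g,g')\mapsto E[e^{i(\beta(g)-\beta(g'))}]$ equals one for almost all pairs of independent copies of $A_k$. This function is continuous by dominated convergence. Hence
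$$\beta(g)-\beta(g')\in2\pi\mathbb Z\quad\text{a.s.}\tag{B.6}$$
whenever $g$ and $g'$ are products of the same number of elements of the support of $\varepsilon_0$.

Call a matrix *loxodromic* if its eigenvalues have distinct moduli. For such $g$, let $\ell(g)$ be the vector of logarithms of the spectral radii of $\wedge^ig$, $i<N$. Let $\pi_i(g)$ be the rank-one spectral projection belonging to the dominant eigenvalue of $\wedge^ig$.

Let $g,h\in\Sigma$ be such that $g$, $h$ and $gh$ are loxodromic. By Zariski density, there is $u\in\Sigma$ with $\pi_i(g)(\wedge^iu)\pi_i(h)\ne0$ for all $i$. Almost surely, the sequences
$$\beta((gh)^nu)-n\,t\cdot\ell(gh)\qquad\text{and}\qquad\beta(g^nuh^n)-n\,t\cdot(\ell(g)+\ell(h))$$
converge to finite limits. The words $(gh)^nu$ and $g^nuh^n$ have the same length, so (B.6) applies to them. Subtracting the relations for $n$ and $n+1$ and letting $n\to\infty$ gives
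$$t\cdot(\ell(gh)-\ell(g)-\ell(h))\in2\pi\mathbb Z.$$
By a theorem of Benoist ([2]; see Chapter 7 of [4]), these vectors $\ell(gh)-\ell(g)-\ell(h)$ generate a dense subgroup of $\mathbb R^{N-1}$ when $\Sigma$ is Zariski dense. Hence $t=0$, and the proof is complete. □
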